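\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\add}{\mathsf{add}}
\newcommand{\mon}{\mathsf{mon}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand\bpf[1][]{\smallskip\noindent{\bf Proof#1.}\quad}
\newcommand\epf{\hfill$\Box$\medskip}
\newcommand{\problem}[2]{\par\medskip\noindent
  \parbox{\textwidth}{{\sf\large #1}\\ #2}\par\medskip}

\begin{document}

\title{Ensemble computation and the monotone circuit minimization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The problem {\sf ensemble computation} asks for the fewest disjoint unions that
build $N$ given subsets of an $N$-element set. Equivalently, it asks for the
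shortest cancellation-free program for a $0/1$ matrix. It was known to be hard
to approximate within a small constant factor. We prove that it is NP-hard to
approximate within $N^{1/2-\eps}$, for every $\eps>0$. The same factor holds for
OR circuits, for monotone Boolean circuits, for addition chains of vectors, and
for monotone arithmetic circuits computing a bilinear form.
\end{abstract}

\section{Introduction}

Our subject is the problem of computing many sums at once while sharing as much
work as possible. We treat two versions of it, {\sf ensemble computation} and
{\sf monotone circuit minimization}.

The {\sf ensemble computation} problem is one of the textbook NP-complete
problems of Garey and Johnson \cite[Problem PO9]{GJ-79}. Given a family of sets,
one must build them all from singletons with the fewest disjoint unions. If the
sets are the rows of a $0/1$ matrix $M$, this is the number of additions needed
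to compute $Mv$ without cancellation. The problem arises in the design of
encoders and ciphers, where Paar's greedy heuristic \cite{P-97} is in common
use. It also arises in the simultaneous evaluation of monomials \cite{P-80} and
in automatic differentiation \cite{N-08}.

Boyar, Matthews and Peralta \cite{BMP-13} proved that finding a shortest linear
program is MAX~SNP-hard, and their proof applies to the cancellation-free
problem as well. Like the proof of Garey and Johnson, it starts from vertex
cover. A graph with $m$ edges and cover number $\tau\le m$ becomes an instance
with optimum $m+\tau$, so this route cannot give a factor above $2$. Recent
hardness results for CNOT circuits \cite{AAA-26} and for shift-and-add sequences
\cite{FCLS-26} also start from vertex cover. To our knowledge it has remained
open whether {\sf ensemble computation} has a constant-factor approximation. The
obvious algorithm, which builds each of $N$ sets separately, has ratio $N$.

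The {\sf monotone circuit minimization} problem has the same input. Now each row
stands for the OR of its variables, and any circuit of AND and OR gates is
allowed. Circuits for such functions are surveyed by Jukna and Sergeev
\cite{JS-13}. (Cavalar et al.\ \cite{CRGS-26} study monotone circuit size in a
different setting, that of learning, under the exponential time hypothesis.)

The work closest to ours is that of Find et al.\ \cite{FGJKKK-16}. For a matrix
$A$ without large all-ones submatrices, they bound the size of OR circuits for
$B\otimes A$ from below in terms of the Boolean rank of $B$. Boolean rank is
hard to approximate \cite{CHHK-14}, and the two results together point to
polynomial hardness for circuits of OR gates, although we have not seen this
recorded. That argument does not reach {\sf ensemble computation}, because the
small circuits it provides take unions of overlapping sets.

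\medskip\noindent{\bf Our contribution.}
We show that, unless P${}={}$NP, neither problem has a constant-factor
approximation, or even an $N^{o(1)}$-approximation. Write $\add(M)$ and
$\mon(M)$ for the two optima, so that $\mon(M)\le\add(M)$.

\begin{theorem}\label{main}
For every $\eps\in(0,1/4)$ it is NP-hard, under deterministic polynomial-time
many-one reductions, to distinguish $N\times N$ matrices $M$ over $\{0,1\}$ with
\[
  \add(M)\le N^{1+\eps}
  \qquad\text{from those with}\qquad
  \mon(M)\ge N^{3/2-\eps}.
\]
\end{theorem}

We take our plan from Gottlieb and Neylon's reduction of {\sf min unsatisfy} to
{\sf matrix sparsification} \cite{GN-10}. They form a Kronecker product of the
hard instance with a matrix that provably cannot be sparsified, built from a
Vandermonde matrix. They make this factor so large that it outweighs all the
fixed costs of the construction. Each unit of the original objective then
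carries a heavy price, and the approximation gap survives. This is just what the
vertex cover reductions lack, since there the fixed cost $m$ swamps the
objective $\tau$.

We apply the plan to graph coloring. The heavy factor is a matrix $W$ that a
good solution evaluates once per color. Disjointness creates a new difficulty:
the solution must also evaluate the \emph{complement} of $W$ once per vertex.
Our main technical step is therefore an explicit matrix that needs almost
quadratic monotone circuits, while its complement needs only an almost linear
number of additions. Gaps between a matrix and its complement were shown for OR
circuits by Katz \cite{K-12} and Sergeev \cite{S-14}. We need the easy side to
use disjoint unions only, and we obtain this from a Vandermonde matrix.

Section~\ref{pre} defines the problems and states the results that we cite.
Section~\ref{hard} builds $W$ and proves Theorem~\ref{main}.
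Section~\ref{related} carries the theorem over to other models and says what it
leaves open.

\section{Preliminaries}\label{pre}

\subsection{Matrices and notation}

\noindent{\bf Matrices.}
We write $M(y,x)$ for the entry in row $y$ and column $x$. The identity matrix
is $I$, and the all-ones matrix is $J$. The {\em complement} of a $0/1$ matrix
$W$ is $\overline W=J-W$. The Kronecker product is given by
$(P\otimes Q)((a,y),(a',x))=P(a,a')\,Q(y,x)$. A {\em rectangle} of $M$ is a set
$R\times C$ of positions, where $R$ is a set of rows and $C$ a set of columns,
on which $M$ is identically $1$. A {\em matching} is a set of positions that lie
in distinct rows and distinct columns.

\medskip\noindent{\bf Graphs.}
Graphs are simple and undirected. The chromatic number of $G$ is $\chi(G)$. For
a vertex set $U$, the size of a largest independent set inside $U$ is
$\alpha(U)$.

\subsection{Minimization problems}

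For each problem we list the instances $\mathcal I$, the solutions $S$, and the
measure $m$ to be minimized.

\problem{ensemble computation (EC)}{
$\mathcal I_{\sf EC}=$ an $N\times N$ matrix $M$ over $\{0,1\}$\\
$S_{\sf EC}(M)=$ sequences of unions, each of two disjoint sets that are
singletons, empty, or built earlier, after which the support of every row of $M$
is available\\
$m_{\sf EC}=$ the number of unions; the optimum is $\add(M)$}

\problem{monotone circuit minimization (MCM)}{
$\mathcal I_{\sf MCM}=$ an $N\times N$ matrix $M$ over $\{0,1\}$\\
$S_{\sf MCM}(M)=$ circuits of two-input AND and OR gates, over variables $v_x$
and the constants $0,1$, that compute $\bigvee_{x:\,M(y,x)=1}v_x$ for every row
$y$\\
$m_{\sf MCM}=$ the number of gates; the optimum is $\mon(M)$}

Replacing each union by an OR gate shows that $\mon(M)\le\add(M)$.

We will describe solutions of {\sf EC} as programs that compute the linear forms
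$Mv$ from the variables $v_x$ and the constant $0$ by additions alone. This is
the same problem. All coefficients in such a program are nonnegative integers,
and the outputs have coefficients $0$ and $1$. Hence every addition that
contributes to an output adds two $0/1$ forms with disjoint supports.

\subsection{Tools}

We rely on two published theorems. The first is Zuckerman's derandomization
\cite{Z-07} of a result of Feige and Kilian \cite{FK-98}.

\begin{theorem}[Zuckerman]\label{coloring}
For every $\delta\in(0,1/2)$ it is NP-hard to distinguish $n$-vertex graphs with
$\chi(G)\le n^{\delta}$ from those with $\chi(G)\ge n^{1-\delta}$.
\end{theorem}

The second is a weak form of Li's two-source extractor \cite{L-16}, which
extends that of Chattopadhyay and Zuckerman \cite{CZ-19} to many output bits.

\begin{theorem}[Li]\label{extractor}
Fix an integer $t\ge1$ and reals $\gamma,\eta>0$. For all large $b$ there is a
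map $\Ext:\{0,1\}^b\times\{0,1\}^b\to\{0,1\}^t$, computable in time polynomial
in $b$, with the following property. If $Y$ and $X$ are independent, and neither
takes any value with probability above $2^{-\gamma b}$, then $\Ext(Y,X)$ is
within statistical distance $\eta$ of uniform.
\end{theorem}

We also use two standard facts, whose proofs are short.

\begin{lemma}\label{yates}
If $A_1,\dots,A_h$ are $q\times q$ matrices over $\{0,1\}$, then
$\add(A_1\otimes\dots\otimes A_h)\le hq^{h+1}$.
\end{lemma}

\bpf
The matrix is the product of the $h$ matrices
$I\otimes\dots\otimes A_j\otimes\dots\otimes I$. Each has $q^h$ rows with at
most $q$ ones per row. Apply them in turn. (This is Yates's algorithm.)
\epf

\begin{lemma}\label{hall}
Every graph on $n\ge2$ vertices has a nonempty vertex set $U$ with
$|U|/\alpha(U)\ge(\chi(G)-1)/\ln n$.
\end{lemma}

\bpf
Let $\rho$ be the maximum of $|U|/\alpha(U)$. Removing a largest independent set
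removes at least a $1/\rho$ fraction of the remaining vertices. After
$\lceil\rho\ln n\rceil$ removals no vertex remains, so $\chi(G)\le\rho\ln n+1$.
\epf

\section{Hardness of approximation}\label{hard}

The proof has three parts. We first give a condition under which a matrix has no
small monotone circuit. We then construct a matrix that meets this condition and
has a cheap complement. Finally we combine that matrix with a graph.

\subsection{Incompressible matrices}

A circuit saves work when one of its gates serves many entries of the matrix.
The next definition limits how often this can happen.

\begin{definition}
Let $\Gamma$ be a set of positions at which $M$ equals $1$, and let $L\ge1$. We
call $\Gamma$ {\em $L$-scattered} in $M$ if no rectangle of $M$ contains a
matching of more than $L$ positions of $\Gamma$.
\end{definition}

The following bound is a variant of those of Nechiporuk, Mehlhorn and Pippenger
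for Boolean sums (see \cite{JS-13}). Its proof follows a path through the
circuit in the manner of Karchmer and Wigderson \cite{KW-90}.

\begin{lemma}\label{lower}
If $M$ has $N$ rows and $\Gamma$ is $L$-scattered in $M$, then
\[ \mon(M)\ \ge\ \frac{|\Gamma|-NL}{2L^2}. \]
\end{lemma}

\bpf
Fix a circuit for $M$ with $s$ gates. For a column $x$, let $e_x$ be the input
whose only $1$ is at $x$. For a row $y$, let $f_y$ be the input that is $1$
exactly at the columns $x$ with $M(y,x)=0$. For each node $g$ put
\[ R_g=\{y: g(f_y)=0\},\qquad C_g=\{x: g(e_x)=1\}. \]
Then $R_g\times C_g$ is a rectangle of $M$. Indeed, $M(y,x)=0$ gives
$e_x\le f_y$, and hence $g(e_x)\le g(f_y)$.

By K\H{o}nig's theorem, the positions of $\Gamma$ in this rectangle are covered
by a set of rows $R^*_g$ and a set of columns $C^*_g$ with
$|R^*_g|+|C^*_g|\le L$. If $g$ is the variable $v_x$, then $C_g=\{x\}$, and we
choose $R^*_g=\emptyset$ and $C^*_g=\{x\}$.

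Take $(y,x)\in\Gamma$. It lies in the rectangle of the output node $o$ for row
$y$. If it lies in the rectangle of a gate, then it lies in the rectangle of one
of that gate's inputs. For an OR gate, take an input that is $1$ on $e_x$. For
an AND gate, take an input that is $0$ on $f_y$. The rectangles of the constants
are empty, so we obtain a path from $o$ to a variable along which every
rectangle contains $(y,x)$.

If $y\notin R^*_o$, then $x\in C^*_o$. This accounts for at most $L$ positions
in each row, and so for at most $NL$ in all. Otherwise $y\in R^*_g$ at the first
node of the path but not at the last. The path then has a step from a gate $g$
to an input $g'$ of $g$ with $y\in R^*_g$ and $y\notin R^*_{g'}$, and so
$(y,x)\in R^*_g\times C^*_{g'}$. There are at most $2s$ pairs $(g,g')$, and each
accounts for at most $L^2$ positions. Thus $|\Gamma|\le NL+2sL^2$.
\epf

\subsection{Building an incompressible matrix with a cheap complement}

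\begin{theorem}\label{gadget}
Fix an integer $h\ge2$. Let $q$ be a sufficiently large power of two, and let
$T=q^h$. In time polynomial in $q$ one can construct a $T\times T$ matrix $W$
over $\{0,1\}$ and a set $\Gamma_0$ of positions such that:
\begin{enumerate}
\item[(1)] $\add(\overline W)\le 2h^2qT$;
\item[(2)] $|\Gamma_0|\ge T^2/2$;
\item[(3)] $\Gamma_0$ is $q$-scattered in $W$.
\end{enumerate}
\end{theorem}

By Lemma~\ref{lower}, this matrix has $\mon(W)=\Omega(T^{2-2/h})$, whereas
$\add(\overline W)=O(T^{1+1/h})$. We give the construction first, and then prove
the three properties.

\paragraph{The index set.}
Put $\ell=2h-1$. Take an $\ell\times h$ Vandermonde matrix over $\F_q$ with
distinct nodes, and let $\mathcal X\subseteq\F_q^\ell$ be its column span, a
Reed--Solomon code. Any $h$ rows of this matrix are independent. Therefore:
\begin{quote}
$(*)$\quad The projection of $\mathcal X$ onto any $h$ coordinates is a
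bijection onto $\F_q^h$.
\end{quote}
This is the finite-field form of the property behind the unsparsifiable matrices
of \cite{GN-10}. The rows and the columns of $W$ are both indexed by
$\mathcal X$, which has $T$ elements.

\paragraph{The tests.}
Write $q=2^b$ and identify $\F_q$ with $\{0,1\}^b$. Take $\Ext$ from
Theorem~\ref{extractor} with
\[ t=2\ell,\qquad \gamma=1/\ell,\qquad \eta=4^{-\ell}/(2\ell). \]
For $j=1,\dots,\ell$, define a $q\times q$ matrix $Z_j$ as follows. The entry
$Z_j(u,u')$ is $0$ if the first $2j$ bits of $\Ext(u,u')$ are all zero, and it
is $1$ otherwise. If $Y$ and $X$ are independent, and neither takes any value
with probability above $q^{-1/\ell}$, then
\begin{equation}\label{prob}
  \bigl|\Pr[Z_j(Y,X)=0]-4^{-j}\bigr|\le\eta .
\end{equation}
For $y,x\in\mathcal X$ put $z_j(y,x)=Z_j(y_j,x_j)$. We say that test $j$
{\em fails} at $(y,x)$ when $z_j(y,x)=0$.

\paragraph{The matrix.}
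Reading indices modulo $\ell$, define $0/1$ matrices $F_1,\dots,F_\ell$ entry by
entry:
\[ F_i=(1-z_i)\,z_{i+1}\,z_{i+2}\cdots z_{i+h-1}. \]
These matrices have disjoint supports. To see this, note that $\ell=2h-1$, so of
any two distinct indices one is among the $h-1$ successors of the other. If $j$
is among the successors of $i$, then $F_i=1$ requires $z_j=1$, while $F_j=1$
requires $z_j=0$. Hence
\[ W=J-F_1-\dots-F_\ell \]
is a $0/1$ matrix. It equals $1$ where no test fails, and it equals $0$ where
exactly one test fails. Let $\Gamma_0$ be the set of positions where no test
fails.

This cyclic formula is a familiar example in query complexity. For $h=2$ it is
the not-all-equal function used by Nisan and Wigderson \cite{NW-95}. The first
step in the next proof is likewise borrowed: it is a simple form of the density
restoration used in lifting theorems \cite{GLMWZ-16}.

\begin{lemma}\label{scattered}
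The set $\Gamma_0$ is $q$-scattered in $W$.
\end{lemma}

\bpf
Suppose that a rectangle of $W$ contains a matching
$\mathcal M\subseteq\Gamma_0$ of size greater than $q$. Put $K=q^{1/\ell}$. We
shrink $\mathcal M$ in rounds, starting with all $\ell$ coordinates {\em free}.
Suppose that for some free coordinate $j$, more than a $1/K$ fraction of the
positions $(y,x)\in\mathcal M$ have the same value of $y_j$. Then we keep only
those positions, and we call $j$ {\em fixed on the rows}. We do the same for
$x_j$, and call $j$ {\em fixed on the columns}. A fixed coordinate is no longer
free, so the process stops after at most $\ell$ rounds. At that point
$|\mathcal M|>q/K^\ell=1$.

Some coordinate is still free. Otherwise at least $h$ of the $2h-1$ coordinates
would be fixed on the same side. By $(*)$, all positions of $\mathcal M$ would
then share a row, or all would share a column. This is impossible in a matching
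with at least two positions.

Now draw $(y,x)$ and $(y',x')$ independently and uniformly from $\mathcal M$.
The position $(y,x')$ lies in the rectangle, so $W(y,x')=1$ always.

The test of a fixed coordinate never fails at $(y,x')$. If $j$ is fixed on the
rows, then $z_j(y,x')=z_j(y',x')=1$. If $j$ is fixed on the columns, then
$z_j(y,x')=z_j(y,x)=1$.

For a free coordinate $j$, the variables $y_j$ and $x'_j$ are independent, and
neither takes any value with probability above $1/K$. So (\ref{prob}) applies to
them. Let $i$ be the least free coordinate. The probability that test $i$ fails
at $(y,x')$ and no other test does is at least
\[ 4^{-i}-\sum_{j>i}4^{-j}-\ell\eta
   \ \ge\ \tfrac23\,4^{-i}-\tfrac12\,4^{-\ell}\ >\ 0. \]
In that event $W(y,x')=0$, a contradiction.
\epf

\bpf[ of Theorem~\ref{gadget}]
The construction takes time polynomial in $q$, and property (3) is
Lemma~\ref{scattered}.

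For (1), note that $F_i(y,x)$ depends only on the coordinates $i,\dots,i+h-1$ of
$y$ and of $x$. By $(*)$ we may use these $h$ coordinates to index the rows and
the columns. With this indexing,
\[ F_i=\overline{Z_i}\otimes Z_{i+1}\otimes\dots\otimes Z_{i+h-1}. \]
Lemma~\ref{yates} gives $\add(F_i)\le hqT$. Since $\overline W=\sum_iF_i$, we
get $\add(\overline W)\le\ell(hq+1)T\le2h^2qT$.

For (2), choose $y$ and $x$ independently and uniformly from $\mathcal X$. Each
$y_j$ and each $x_j$ is uniform on $\F_q$, by $(*)$. By (\ref{prob}), some test
fails with probability at most $\sum_j4^{-j}+\ell\eta<1/2$.
\epf

\subsection{Reduction from graph coloring}

The idea of the reduction is as follows. Each vertex of a graph receives its own
block of inputs and its own block of outputs, joined by a copy of $W$. The
inputs of a vertex must not reach the outputs of its neighbors, so adjacent
vertices cannot share a copy of $W$. The vertices of one color class can share a
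copy, by adding their inputs together first. This delivers some unwanted terms
to each vertex, and they cannot be subtracted. Instead we add the matching terms
of $\overline W$, which fills the affected blocks up to $J$. The resulting
matrix does not depend on the coloring. A copy of $W$ costs about $T^2$, and
everything else costs little more than $T$ per vertex. Once $T$ is as large as
the number of vertices, the copies of $W$ dominate.

Fix $h\ge6$, and let $G=(V,E)$ be a graph on $n$ vertices, with $n$ large. Let
$q$ be the least power of two with $q^h\ge n$, and take $W$ and $\Gamma_0$ from
Theorem~\ref{gadget}. Put $N=nT$. Then
\begin{equation}\label{sizes}
  q<2n^{1/h},\qquad n\le T<2^hn,\qquad n^2\le N<2^hn^2 .
\end{equation}
The rows and columns of $M$ are indexed by $V\times\mathcal X$, and
\[
M\bigl((a,y),(a',x)\bigr)=
\begin{cases}
W(y,x)&\text{if }a=a',\\
0&\text{if }\{a,a'\}\in E,\\
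1&\text{otherwise.}
\end{cases}
\]
In short, $M=I\otimes W+H\otimes J$, where $H$ is the adjacency matrix of the
complement of $G$.

\begin{lemma}\label{complete}
If $G$ is $k$-colorable, then $\add(M)\le kT^2+(2h^2q+8)N$.
\end{lemma}

\bpf
Fix a proper $k$-coloring. Let $S(a,a')=1$ if $a$ and $a'$ have the same color,
and $S(a,a')=0$ otherwise. Vertices of the same color are not adjacent, so
$H=(S-I)+D$ for a $0/1$ matrix $D$. Since $W+\overline W=J$,
\[ M=S\otimes W\ +\ (S-I)\otimes\overline W\ +\ D\otimes J . \]
We apply the three terms separately. Let $v_a$ be the vector of the $T$
variables that belong to vertex $a$.

For the first term, add up the vectors $v_a$ in each color class, using at most
$N$ additions in all. Apply $W$ to each of the $k$ sums, using at most $kT^2$
additions. The result for a class serves every vertex of that class.

For the second term, compute $\overline Wv_a$ for every $a$. By
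Theorem~\ref{gadget} this takes at most $2h^2qN$ additions. Each vertex needs
the sum of these vectors over the other vertices of its class. Order each class
and form all prefix sums and all suffix sums. Each required vector is one prefix
sum plus one suffix sum, so this step takes at most $3N$ additions.

For the third term, add up the entries of each $v_a$, using at most $N$
additions. Apply $D$ to the $n$ totals, using at most $n^2\le N$ additions. The
result for vertex $a$ serves every row $(a,y)$.

Adding the three terms takes $2N$ further additions.
\epf

\begin{lemma}\label{sound}
For every nonempty $U\subseteq V$, the set
\[ \Gamma=\bigl\{\bigl((a,y),(a,x)\bigr): a\in U,\ (y,x)\in\Gamma_0\bigr\} \]
is $(\alpha(U)\,q)$-scattered in $M$.
\end{lemma}

\bpf
Consider a matching of positions of $\Gamma$ inside a rectangle of $M$. Suppose
that it contains $((a,y),(a,x))$ and $((a',y'),(a',x'))$ with $a\ne a'$. Then
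$M((a,y),(a',x'))=1$, so $a$ and $a'$ are not adjacent. Hence at most
$\alpha(U)$ vertices occur in the matching. The positions that belong to one
vertex form a matching of positions of $\Gamma_0$ inside a rectangle of $W$.
There are at most $q$ of these.
\epf

\bpf[ of Theorem~\ref{main}]
Choose an integer $h\ge6$ with $4/h<\eps$, and apply Theorem~\ref{coloring} with
$\delta=1/h$. Graphs of bounded size can be decided directly, so we assume that
$n$ is large. The matrix $M$ is built in polynomial time. The implied constants
below depend only on $h$.

Suppose that $\chi(G)\le n^{1/h}$. By Lemma~\ref{complete} and (\ref{sizes}),
\[ \add(M)=O(n^{1/h}N)=O\bigl(N^{1+1/(2h)}\bigr), \]
which is at most $N^{1+\eps}$.

Suppose instead that $\chi(G)\ge n^{1-1/h}$. Lemma~\ref{hall} gives a set $U$
with $|U|/\alpha(U)\ge n^{1-2/h}$. In particular $|U|\ge n^{1-2/h}$ and
$\alpha(U)\le n^{2/h}$. The set $\Gamma$ of Lemma~\ref{sound} is then
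$L$-scattered for $L=2n^{3/h}$, and
\[ |\Gamma|\ \ge\ |U|\,T^2/2\ \ge\ n^{3-2/h}/2 . \]
Because $h\ge6$, we have $NL=O(n^{2+3/h})\le n^{3-2/h}/4$. Lemma~\ref{lower} now
gives
\[ \mon(M)\ \ge\ \frac{n^{3-2/h}/4}{8n^{6/h}}\ =\ \frac{n^{3-8/h}}{32}
   \ =\ \Omega\bigl(N^{3/2-4/h}\bigr), \]
which is at least $N^{3/2-\eps}$.
\epf

\section{Extending the hardness to related problems}\label{related}

In Theorem~\ref{main} the small programs use only disjoint unions, while the
lower bound allows arbitrary monotone gates. The theorem therefore applies to
every model that lies between the two.

\begin{corollary}\label{models}
For every $\eps\in(0,1/2)$, it is NP-hard to approximate each of the following
within a factor $N^{1/2-\eps}$, given an $N\times N$ matrix $M$ over $\{0,1\}$:
\begin{enumerate}
\item[(1)] the optima of {\sf ensemble computation} and {\sf monotone circuit
minimization};
\item[(2)] the least number of two-input OR gates that compute the ORs of the
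rows;
\item[(3)] the least length of a cancellation-free linear program for $Mv$, over
any fixed field;
\item[(4)] the least number of edges in a directed acyclic graph with $N$ marked
sources and $N$ marked sinks in which source $x$ reaches sink $y$ exactly when
$M(y,x)=1$;
\item[(5)] the least number of multiplications that compute all the monomials
$\prod_xv_x^{M(y,x)}$, that is, the length of a shortest addition chain for the
rows of $M$;
\item[(6)] the least size of a monotone arithmetic circuit for the single
polynomial $u^TMv$.
\end{enumerate}
\end{corollary}

\bpf
It suffices to show that each quantity is $\Omega(\mon(M))$ and
$O(\add(M)+N)$. We then apply Theorem~\ref{main} with $\eps/3$ in place of
$\eps$. For (1) and (2) the two bounds are immediate.

(3) Each step of a cancellation-free program forms a linear combination of two
earlier forms, and its support is the union of their supports. So the supports
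are computed by an OR circuit of the same size. Conversely, every solution of
{\sf EC} is such a program.

(4) A graph with $s$ edges gives an OR circuit with at most $s$ gates. A
solution of {\sf EC} with $s$ unions gives a graph with at most $2s+N$ edges.

(5) Multiplying monomials adds their exponent vectors, so this quantity equals
$\add(M)$.

(6) Here the circuit uses two-input additions and multiplications and
nonnegative real constants. Computing $Mv$ and then its inner product with $u$
takes at most $\add(M)+2N$ gates. Conversely, take a circuit with $s$ gates for
$u^TMv$. The construction of Baur and Strassen \cite{BS-83} computes all first
partial derivatives of this polynomial with $O(s)$ gates. It applies the sum and
product rules from the output backwards, so it introduces no subtraction and no
negative constant. The derivative with respect to $u_y$ is $(Mv)_y$. Set $u=0$,
and replace addition by OR, multiplication by AND, and each positive constant by
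$1$. On a Boolean input, each gate now reports whether its former value is
positive. Hence $\mon(M)=O(s)$.
\epf

\subsection{Programs with cancellation}

Our matrices become easy once subtraction is allowed. For every graph $G$,
\[ M=(I+H)\otimes J\ -\ I\otimes\overline W . \]
The first term takes at most $2N$ additions, and the second at most $2h^2qN$.
Both programs can be written down in polynomial time, without a coloring. We
record the consequence.

\begin{corollary}
Theorem~\ref{main} remains true when $M$ is given together with a program for
$Mv$ that has at most $N^{1+\eps}$ additions and subtractions, in which each
output involves just one subtraction, performed last.
\end{corollary}

So it is NP-hard to tell whether the subtractions in a nearly linear-size
program can be removed at almost no cost, or only at a polynomial cost. For the
same reason, our reduction says nothing about the unrestricted shortest linear
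program problem of \cite{BMP-13}, and we do not settle its approximability. Nor
do we determine the best exponent for {\sf ensemble computation}: the ratio $N$
is achievable, and every ratio $N^{1/2-\eps}$ is NP-hard.

\end{document}
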